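# On extremal mappings and convex models of homogeneous domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** By studying the multiplier in the Euler–Lagrange equation of a complex geodesic, we prove that a Siegel domain is biholomorphic to a bounded convex domain if and only if it is symmetric. In particular, every bounded convex homogeneous domain is symmetric, as conjectured by Gindikin.

## 1. Introduction and the main results

Let $U\neq\{0\}$ be a real vector space and $W$ a complex one, both of finite dimension ($W=\{0\}$ is allowed). Let $\Omega\subset U$ be a non-empty open convex cone containing no line. Let $H:W\times W\to U_{\mathbb C}$ be Hermitian, linear in the first variable, with $H(u,u)\in\bar\Omega\setminus\{0\}$ for $u\neq0$. Then
$$S:=\{(z,u)\in U_{\mathbb C}\times W:\ \operatorname{Im}z-H(u,u)\in\Omega\}$$
is called a *Siegel domain*. It is convex, contains no complex line, and is biholomorphic to a bounded domain. By [Vin-Gin-Pia], every bounded homogeneous domain is biholomorphic to a Siegel domain.

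A *convex model* of a domain $G\subset\mathbb C^n$ is a biholomorphic mapping of $G$ onto a convex domain. Our purpose is to determine which Siegel domains have a *bounded* convex model.

The question arises from the theory of extremal discs. Extending [Pol], Edigarian [Edi 1] derived an Euler–Lagrange equation for extremal discs and solved it in all complex ellipsoids. In a bounded convex domain this equation characterizes the complex geodesics ([Lem], [Roy-Won-Kra], [Jar-Pfl-Zei]). Without convexity it does not ([Edi 1], Remark 5). One would therefore like to know which domains can be made bounded and convex by a change of coordinates. The symmetrized bidisc cannot ([Cos], [Edi 2]), whereas every bounded symmetric domain can, by its Harish-Chandra realization. A homogeneous domain has both a bounded realization and a convex one, and the classical problem is whether the two properties can be combined.

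**Problem.** Is every bounded convex homogeneous domain symmetric?

The affirmative answer is a conjecture usually attributed to Gindikin. The closest earlier results known to us are the following. Kai [Kai] proved that a Cayley transform of a homogeneous Siegel domain has convex image only if the domain is symmetric. Mok and Tsai [Mok-Tsa] found all convex models of irreducible symmetric domains of rank $\geq2$, and Suffridge [Suf] found those of the polydisc. Frankel [Fra] proved symmetry of hyperbolic convex domains covering a compact manifold, which non-symmetric homogeneous domains never do.

We use the following notation:

$E:=$ the unit disc, $\mathbb H:=$ the upper half-plane;

$\mathcal O(G,D):=$ the set of holomorphic mappings $G\to D$;

$\mathfrak{aut}(G):=$ the set of holomorphic vector fields on $G$ whose flow exists for all real times; if $G$ is biholomorphic to a bounded domain, this is the Lie algebra of $\operatorname{Aut}(G)$;

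$\Gamma_p(a,b):=F'(p)^{-1}F''(p)(a,b)$ for a convex model $F$; this is a symmetric bilinear mapping depending holomorphically on $p$.

If $\varphi\in\mathcal O(E,D)$, $\chi\in\mathcal O(D,E)$ and $\chi\circ\varphi=\operatorname{id}_E$, then $\varphi$ is a complex geodesic. We call $\chi'\circ\varphi$ its *multiplier* with respect to $\chi$. Our tool is the following result.

**Theorem 1.** *Let $D\subset\mathbb C^n$ be a convex domain and let $\chi\in\mathcal O(D,E)$. Let $(\lambda,\zeta)\mapsto\varphi_\lambda(\zeta)$ be a holomorphic mapping $E\times E\to D$ such that $\chi\circ\varphi_\lambda=\operatorname{id}_E$ for all $\lambda$. Then for every $X\in\mathfrak{aut}(D)$*
$$\chi'(\varphi_\lambda(\zeta))\,X(\varphi_\mu(\zeta))=\chi'(\varphi_0(\zeta))\,X(\varphi_0(\zeta)),\qquad\lambda,\mu,\zeta\in E.$$
*In particular, if the values of $\mathfrak{aut}(D)$ at some point of $\varphi_0(E)$ span $\mathbb C^n$ over $\mathbb C$, then the multiplier $\chi'\circ\varphi_\lambda$ does not depend on $\lambda$.*

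**Remark 2.** In a smooth bounded convex domain, $\chi'\circ\varphi$ plays the role of the mapping $g$ in the Euler–Lagrange equation of [Edi 1], Corollary 3. Convex duality, as in [Roy-Won-Kra], then shows that all extremals of one problem share their multiplier. In Theorem 1 the vector fields replace smoothness. Some such assumption is needed, as one sees from $D=\{|z_1|+|z_2|<1\}\times E$, $\chi=z_1+z_2z_3$, $\varphi_\lambda(\zeta)=(\zeta,0,\lambda)$.

**Corollary 3.** *Let $G\subset\mathbb C^n$ be a domain such that the values of $\mathfrak{aut}(G)$ span $\mathbb C^n$ over $\mathbb C$ at every point, and let $F$ be a convex model of $G$. Let $h$ be an affine function with linear part $h'$ such that $h(G)\subset\mathbb H$. Suppose that $p,e,\xi\in\mathbb C^n$ and $\varepsilon>0$ satisfy*
$$\varphi_\lambda(\zeta):=p+(\zeta-i)e+\varepsilon\lambda\xi\in G,\qquad h(\varphi_\lambda(\zeta))=\zeta,\qquad\lambda\in E,\ \zeta\in\mathbb H.$$
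*Then $h'(\Gamma_p(\xi,b))=0$ for all $b\in\mathbb C^n$.*

Our main result requires no homogeneity.

**Theorem 4.** *A Siegel domain is biholomorphic to a bounded convex domain $D$ if and only if it is symmetric. Moreover, any such $D$ is affinely equivalent to a product $D_1\times\dots\times D_k$ in which each factor is either*

(a) *a bounded convex domain biholomorphic to a Euclidean ball, or*

(b) *an irreducible bounded symmetric domain of rank $\geq2$ in its Harish-Chandra realization.*

Together with [Vin-Gin-Pia], this solves the Problem.

**Corollary 5.** *Every bounded convex homogeneous domain is symmetric. Up to affine equivalence, these domains are exactly the products described in Theorem 4.*

It has also been asked whether every Kobayashi hyperbolic convex domain is biholomorphic to a bounded convex one (cf. the problem list [For-Kim]). For $n=1$ this follows from the Riemann mapping theorem. It fails in every other dimension.

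**Theorem 6.** *Let $n\geq2$ and*
$$G_n:=\{z\in\mathbb C^n:\ \operatorname{Im}z_1>0,\dots,\operatorname{Im}z_n>0,\ \operatorname{Im}(z_1+\dots+z_n)>1\}.$$
*Every convex model of $G_n$ is affine. In particular, none is bounded.*

Theorem 1 and Corollary 3 are proved in §2, Theorem 4 in §3, and Theorem 6 in §4.

**Remark 7.** The idea that discs in the boundary restrict convex models goes back to [Suf] and [Mok-Tsa]. Averaging in a convex model was used in [Cos] and [Edi 2], and the rescaling at the end of §3 is that of [Fra]. The new points are Theorem 1, which needs no information on the boundary of the model, and the construction of automorphisms of $S$ from it. We do not know whether a Siegel domain with a bounded $\mathbb C$-convex realization must be symmetric.

## 2. Proof of Theorem 1

*Proof of Theorem 1.* Fix $t\in(0,1]$ and put
$$\Psi(\lambda,\mu,\zeta):=\chi\big((1-t)\varphi_\lambda(\zeta)+t\varphi_\mu(\zeta)\big).$$
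By convexity, $\Psi\in\mathcal O(E^3,E)$. Since $\Psi(0,0,\zeta)=\zeta$, the self-map $\zeta\mapsto\Psi(\lambda\zeta^2,\mu\zeta^2,\zeta)$ of $E$ has the form $\zeta+O(\zeta^2)$. By the Schwarz lemma it is the identity. The points $(\lambda\zeta^2,\mu\zeta^2,\zeta)$ cover a non-empty open subset of $E^3$. Hence
$$\Psi(\lambda,\mu,\zeta)=\zeta\quad\text{on }E^3.\tag{1}$$

Let $(\theta_s)_{s\in\mathbb R}$ be the flow of $X$, and define
$$g_s(\zeta):=\chi\big((1-t)\varphi_\lambda(\zeta)+t\,\theta_s(\varphi_\mu(\zeta))\big).$$
Then $g_s\in\mathcal O(E,E)$ for all real $s$, and $g_0=\operatorname{id}_E$ by (1). We have
$$Y_{\lambda\mu}(\zeta):=\frac{\partial g_s(\zeta)}{\partial s}\Big|_{s=0}=t\,\chi'\big((1-t)\varphi_\lambda(\zeta)+t\varphi_\mu(\zeta)\big)X(\varphi_\mu(\zeta)).$$
By the Schwarz–Pick lemma, for fixed $\zeta$ the function
$$s\mapsto\log|g_s'(\zeta)|-\log(1-|g_s(\zeta)|^2)$$
has a maximum at $s=0$. Its derivative there vanishes, which means that
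$$\operatorname{Re}\Big((1-|\zeta|^2)Y_{\lambda\mu}'(\zeta)+2\bar\zeta\,Y_{\lambda\mu}(\zeta)\Big)=0.$$
The expression in brackets is holomorphic in $(\lambda,\mu)$ and purely imaginary, so it does not depend on $(\lambda,\mu)$. Thus $Z:=Y_{\lambda\mu}-Y_{00}$ satisfies
$$Z'+\bar\zeta\,(2Z-\zeta Z')=0\quad\text{on }E.$$
Applying $\partial/\partial\bar\zeta$ gives $2Z-\zeta Z'=0$. Then $Z'=0$, and hence $Z=0$. Dividing by $t$ and letting $t\to0$, we obtain the first assertion.

For the second, take $\mu=0$. The covector $\chi'(\varphi_\lambda(\zeta))-\chi'(\varphi_0(\zeta))$ annihilates all values of $\mathfrak{aut}(D)$ at $\varphi_0(\zeta)$. These values span $\mathbb C^n$ for $\zeta$ in a non-empty open set, and the identity principle ends the proof. ∎

*Proof of Corollary 3.* Let $\omega:\mathbb H\to E$ be biholomorphic. Apply Theorem 1 to the domain $F(G)$, the function $\omega\circ h\circ F^{-1}$ and the discs $F\circ\varphi_\lambda\circ\omega^{-1}$. Evaluating the multiplier at $\omega(i)$, we see that
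$$h'\circ F'(p+\varepsilon\lambda\xi)^{-1}$$
does not depend on $\lambda$. Differentiation at $\lambda=0$ gives $h'\big(\Gamma_p(\xi,F'(p)^{-1}b)\big)=0$ for all $b$. ∎

## 3. Proof of Theorem 4

We identify $U_{\mathbb C}\times W$ with $\mathbb C^n$ and regard $U_{\mathbb C}$ and $W$ as subspaces. Put
$$T:=U+i\Omega=S\cap\{u=0\},\qquad\Omega^*:=\{\ell\in U^*:\ \ell\geq0\text{ on }\Omega\}.$$
Functionals on $U$ are extended complex linearly. For $\ell\in\Omega^*$ the Hermitian form $\ell\circ H$ is semidefinite, so
$$W_\ell:=\{w\in W:\ \ell(H(w,w))=0\}=\{w\in W:\ \ell(H(w,\cdot))=0\}.$$

The domain $S$ has the automorphisms
$$(z,u)\mapsto(z+a+2iH(u,c)+iH(c,c),\,u+c),\quad a\in U,\ c\in W,\tag{2}$$
$$\delta_t(z,u):=(tz,\sqrt t\,u),\quad t>0.$$
The Lie algebra $\mathfrak n$ of the group (2) consists of the fields $(a+2iH(u,c),c)$. Their values span $\mathbb C^n$ at every point, so Corollary 3 applies to $S$. We identify $a\in U$ with the constant field $(a,0)$.

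We call $\Omega$ *decomposable* if $\Omega=\Omega_1+\Omega_2$, where $\Omega_j$ is an open cone in $U_j\neq\{0\}$ and $U=U_1\oplus U_2$.

Let $\mathfrak h\subset\operatorname{End}U$ be the Lie algebra of the group of linear automorphisms of $\Omega$. Let $\mathfrak p$ be the space of symmetric bilinear mappings $Q:U\times U\to U$ such that $Q(a,\cdot)\in\mathfrak h$ for all $a\in U$. We shall need five known results.

**(A)** ([Sch-Vid]) Let $A\in\operatorname{End}U$. If $\ell(Av)=0$ whenever $v\in\bar\Omega$, $\ell\in\Omega^*$ and $\ell(v)=0$, then $A\in\mathfrak h$.

**(B)** ([Kau-Mat-Och]; [Sat], Ch. V) The algebra $\mathfrak{aut}(T)$ consists exactly of the fields $a+Az+Q(z,z)$ with $a\in U$, $A\in\mathfrak h$, $Q\in\mathfrak p$.

**(C)** ([Bor], [Kos]) A bounded homogeneous domain $G$ with $\mathfrak{aut}(G)$ semisimple is symmetric.

**(D)** ([Sat], Ch. V; [Far-Kor], Ch. X) If $T$ is symmetric, then $\bar\Omega$ is the cone of squares of a Euclidean Jordan algebra structure on $U$. Let $\mathbf 1$ be its unit. Then $z\mapsto-z^{-1}$ is an automorphism of $T$, and
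$$\gamma(z):=\mathbf 1-2i(z+i\mathbf 1)^{-1}$$
maps $T$ onto its Harish-Chandra realization. If moreover $\Omega$ is indecomposable and $\dim U\geq2$, then $T$ is irreducible of rank $\geq2$ and $\mathfrak{aut}(T)$ is simple.

**(E)** ([Mok-Tsa]) A bounded convex domain biholomorphic to an irreducible bounded symmetric domain of rank $\geq2$ is an affine image of its Harish-Chandra realization.

In Lemmas 8–11, $F$ is a convex model of $S$ and $D:=F(S)$. We write $\Gamma=(\Gamma^1,\Gamma^2)$ for the components in $U_{\mathbb C}$ and $W$.

**Lemma 8.** *Let $V,Z\subset\mathbb C^n$ be complex subspaces such that $\Gamma_p(V,Z)\subset V$ for all $p\in S$. Then the subspace $F'(p)V$ is constant on each slice $S\cap(p_0+Z)$.*

*Proof.* Let $\alpha$ be a linear functional vanishing on $F'(p_0)V$, and put $\beta(p):=\alpha\circ F'(p)|_V$. For $b\in Z$ we have $\partial_b\beta=\beta\circ\Gamma(\cdot,b)|_V$. Along any segment of the slice starting at $p_0$, this is a linear differential equation with zero initial value. Hence $\beta=0$ on the slice. ∎

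**Lemma 9.** *Let $\ell\in\Omega^*$ and $b\in\mathbb C^n$.*

(a) *If $v\in\bar\Omega$ and $\ell(v)=0$, then $\ell(\Gamma^1_p(v,b))=0$ and $\Gamma^2_p(v,b)\in W_\ell$ for all $p\in S$.*

(b) *If $w\in W_\ell$, $p=(z_0,c)\in S$ and $\xi:=(2iH(w,c),w)$, then*
$$\ell(\Gamma^1_p(\xi,b))=2i\,\ell\big(H(\Gamma^2_p(\xi,b),c)\big).\tag{3}$$

*Proof.* Fix $p=(z_0,c)$ and put $y:=\operatorname{Im}z_0-H(c,c)\in\Omega$. We may assume that $\ell\ne0$, and then that $\ell(y)=1$. The affine function
$$h(z,u):=\ell\big(z-z_0-2iH(u-c,c)\big)+i$$
maps $S$ into $\mathbb H$, because
$$\operatorname{Im}h(z,u)=\ell\big(\operatorname{Im}z-H(u,u)\big)+\ell\big(H(u-c,u-c)\big).$$

Take $v$ as in (a) and $w$ as in (b), and put $\xi:=(v+2iH(w,c),w)$. Choose $\varepsilon\in(0,1)$ so small that
$$e:=y-\varepsilon\big(v+H(w,w)\big)\in\Omega.$$
Note that $\ell(e)=1$. For $\lambda\in E$, $\zeta\in\mathbb H$ and $(z,u)=p+(\zeta-i)e+\varepsilon\lambda\xi$ we compute
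$$\operatorname{Im}z-H(u,u)=(\operatorname{Im}\zeta)\,e+\varepsilon(1+\operatorname{Im}\lambda)\,v+\varepsilon(1-\varepsilon|\lambda|^2)H(w,w)\in\Omega,$$
and $h(z,u)=\zeta$. Corollary 3 now gives (3) for this $\xi$. The case $v=0$ is (b).

For $w=0$ the vector $\xi=v$ does not depend on $p$, and (3) holds at every $p=(z_0,c)\in S$. Since $\Gamma_p$ is holomorphic in $p$, differentiation with respect to $\bar c$ yields $\ell\big(H(\Gamma^2_p(v,b),\cdot)\big)=0$. So $\Gamma^2_p(v,b)\in W_\ell$, and both sides of (3) vanish. ∎

**Lemma 10.** *If $D$ is bounded and $\Omega=\Omega_1+\Omega_2$ is decomposable, then $S=S_1\times S_2$, where $S_j$ is a Siegel domain over $\Omega_j$. Moreover, $D$ is affinely equivalent to $D_1\times D_2$, where $D_j$ is a bounded convex domain biholomorphic to $S_j$.*

*Proof.* Let $L_j:=\{\ell\in\Omega^*:\ell|_{U_j}=0\}$. This set spans the annihilator of $U_j$. Put
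$$W_j:=\bigcap_{\ell\in L_j}W_\ell,\qquad V_j:=(U_j)_{\mathbb C}\oplus W_j.$$
Then $H(W_j,W)\subset(U_j)_{\mathbb C}$. Consequently $H(W_1,W_2)=0$ and $W_1\cap W_2=\{0\}$.

We claim that
$$\Gamma_p(V_j,\mathbb C^n)\subset V_j,\qquad p\in S.\tag{4}$$
As $\Omega_j$ spans $U_j$, Lemma 9(a) gives $\Gamma_p((U_j)_{\mathbb C},\mathbb C^n)\subset V_j$. Now let $w\in W_j$ and $\ell\in L_j$. Since $H(w,c)\in(U_j)_{\mathbb C}$, the part $(2iH(w,c),0)$ of $\xi$ contributes zero to both sides of (3). So (3) holds at every $p$ with the constant vector $(0,w)$ in place of $\xi$. Differentiating with respect to $\bar c$ as before, we get $\Gamma^2_p(w,b)\in W_\ell$ and $\ell(\Gamma^1_p(w,b))=0$. This proves (4).

By Lemma 8, the subspaces $V_j':=F'(p)V_j$ do not depend on $p$. Suppose that a linear functional $\alpha\neq0$ vanishes on $V_1'+V_2'$. Since $U_{\mathbb C}\subset V_1+V_2$, the function $\alpha\circ F$ does not depend on $z$. The projection of $S$ to $W$ is surjective and has connected fibres, so $\alpha\circ F$ is a bounded entire function of $u$. It is therefore constant, which contradicts the invertibility of $F'$.

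Hence $\mathbb C^n=V_1\oplus V_2=V_1'\oplus V_2'$. In particular $W=W_1\oplus W_2$, and $S=S_1\times S_2$ with $S_j\subset V_j$. The component of $F$ in $V_j'$ depends only on the variable in $S_j$, which gives the last assertion. ∎

**Lemma 11.** *If $\Omega$ is indecomposable and $\dim U\geq2$, then $F(T)=D\cap\Lambda$ for an affine subspace $\Lambda$ of complex dimension $\dim U$.*

*Proof.* Let $\mathbb R_+v$ be an exposed ray of $\bar\Omega$, that is, $\mathbb R_+v=\bar\Omega\cap\ker\ell$ for some $\ell\in\Omega^*$. By Lemma 9(a), every vector $w=\Gamma^2_p(v,b)$ satisfies $H(w,w)\in\mathbb R_+v$. If $\mathbb R_+v'$ is a different exposed ray, then $w=\Gamma^2_p(v,v')$ satisfies
$$H(w,w)\in\mathbb R_+v\cap\mathbb R_+v'=\{0\}.$$
Thus $\Gamma^2_p(v,v')=0$.

By Straszewicz's theorem, $\bar\Omega$ is the closed convex hull of its exposed rays. Each of them lies in the linear span $U'$ of the others, for otherwise $U=\mathbb Rv\oplus U'$ would be a decomposition of $\Omega$. Hence also $\Gamma^2_p(v,v)=0$. The exposed rays span $U$, so
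$$\Gamma_p(U_{\mathbb C},U_{\mathbb C})\subset U_{\mathbb C}.$$

By Lemma 8, $F(T)$ lies in an affine subspace $\Lambda$ of the same dimension as $T$. It is open in $\Lambda$ and closed in $D$. Since $D\cap\Lambda$ is connected, the lemma follows. ∎

**Lemma 12.** *Every non-zero ideal $\mathfrak i$ of $\mathfrak{aut}(S)$ contains a non-zero element of $U$.*

*Proof.* Let $\delta:=(z,u/2)$ be the generator of the dilations. The algebra $\mathbb R\delta+\mathfrak n$ is solvable, with derived algebra $\mathfrak n$. By the theorems of Lie and Engel, some non-zero $X=(X^1,X^2)\in\mathfrak i$ commutes with $\mathfrak n$.

As $X$ commutes with $U$, it does not depend on $z$. As it commutes with $(2iH(u,c),c)$, we have
$$\partial_cX^1=2iH(X^2,c),\qquad c\in W.$$
The left side is complex linear in $c$ and the right side is antilinear, so both vanish. Thus $X^2=0$ and $X^1$ is a constant $a\in U_{\mathbb C}$. The flow of $X$ preserves $S$ and $\Omega$ contains no line, so $\operatorname{Im}a=0$. ∎

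**Lemma 13.** *If the tube $T$ has a bounded convex model, then $T$ is symmetric and $\dim\mathfrak p=\dim U$.*

*Proof.* Let $f$ be such a model, and let $\Gamma$ now refer to $f$. By Lemma 9(a), applied with $W=\{0\}$, and by (A), the real and imaginary parts of $\Gamma_z|_{U\times U}$ belong to $\mathfrak p$ for every $z\in T$.

We claim that
$$\text{for every }a\in U\setminus\{0\}\text{ there is }Q\in\mathfrak p\text{ with }\operatorname{tr}Q(a,\cdot)\neq0.\tag{5}$$
If this failed for some $a$, we would have
$$\partial_a\det f'=(\det f')\operatorname{tr}\Gamma(a,\cdot)=0.$$
Then $\det f'$ would be invariant under the translations of $T$ by $\mathbb Ra$. The volume $\int_T|\det f'|^2$ of $f(T)$ would be infinite, a contradiction. In particular, (5) gives $\dim\mathfrak p\geq\dim U$.

Suppose that the radical $\mathfrak r$ of $\mathfrak g:=\mathfrak{aut}(T)$ is non-zero. By Lemma 12 it contains some $a\in U\setminus\{0\}$. For $Q\in\mathfrak p$, the bracket of $a$ with the field $Q(z,z)$ is the linear field $2Q(a,z)$, and by (B) it lies in $[\mathfrak g,\mathfrak r]$. Elements of $[\mathfrak g,\mathfrak r]$ are nilpotent in the adjoint representation. This element acts on $U\subset\mathfrak g$ as $-2Q(a,\cdot)$, so $\operatorname{tr}Q(a,\cdot)=0$. This contradicts (5). Hence $\mathfrak g$ is semisimple.

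Next, fix $y\in\Omega$. We show that the mapping $\mathfrak p\ni Q\mapsto Q(y,y)\in U$ is injective. Let $Q(y,y)=0$ and put $A:=Q(y,\cdot)\in\mathfrak h$. The complete fields $Az$ and $Q(z,z)$ vanish at $iy$, and their derivatives there are $A$ and $2iA$. Both derivatives are skew-Hermitian for the Bergman metric, so $A=0$. By Cartan's uniqueness theorem, $Q=0$.

It follows that $\dim\mathfrak p=\dim U$ and that the above mapping is onto. Thus $\mathfrak hy=U$ for every $y\in\Omega$. All orbits of the linear automorphism group of $\Omega$ are therefore open, so $\Omega$ and $T$ are homogeneous. By (C), $T$ is symmetric. ∎

The last lemma is a form of Frankel's compactness theorem [Fra]. We include a short proof.

**Lemma 14.** *Let $o\in S$, and let $F_j$ be convex models of $S$ with $F_j(o)=0$ and $F_j'(o)=\operatorname{id}$. Then a subsequence converges locally uniformly to a convex model of $S$.*

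*Proof.* Define $m_j\in\mathcal O(S\times S,S)$ by
$$2F_j(m_j(x,y))=F_j(x)+F_j(y).\tag{6}$$
A convex domain without complex lines is taut [Bar], and $m_j(o,o)=o$. So we may assume that $m_j\to m\in\mathcal O(S\times S,S)$ locally uniformly.

Differentiating (6) on the diagonal, we find that the tensor $\Gamma_j$ of $F_j$ equals $-4\,\partial_x\partial_ym_j|_{x=y}$. Hence the $\Gamma_j$ converge locally uniformly. On segments starting at $o$, the matrices $F_j'$ solve the linear equations $\partial_bF_j'=F_j'\,\Gamma_j(b,\cdot)$ with the same initial value. Consequently $F_j$ converges locally uniformly to a mapping $\Phi$ with $\Phi'$ everywhere invertible.

Such a limit of injective mappings is injective. By (6), the open set $\Phi(S)$ contains the midpoint of any two of its points, so it is convex. ∎

*Proof of Theorem 4.* The Harish-Chandra realization of a symmetric domain is bounded and convex, which gives one implication.

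Conversely, let $F$ map $S$ biholomorphically onto a bounded convex domain $D$. By Lemma 10 and induction on $\dim U$, we may assume that $\Omega$ is indecomposable. If $\dim U=1$, then $S$ is biholomorphic to a ball and $D$ is as in (a). So let $\dim U\geq2$. We shall prove that $S$ is symmetric and $D$ is as in (b).

*Step 1: the form of $F$ on $T$.* By Lemma 11, $F|_T$ is a bounded convex model of $T$, with values in $\Lambda$. By Lemma 13, $T$ is symmetric. By (D) and (E),
$$F|_T=A_0\circ\gamma\circ\phi,$$
where $\phi\in\operatorname{Aut}(T)$ and $A_0:U_{\mathbb C}\to\mathbb C^n$ is affine and injective.

Since $\Omega$ is homogeneous, we can write $\phi(z)=\kappa(gz+b)$. Here $g$ is a linear automorphism of $\Omega$, $b\in U$, and $\kappa\in\operatorname{Aut}(T)$ fixes $i\mathbf 1$. By Cartan's theorem on circular domains, $\gamma\circ\kappa\circ\gamma^{-1}$ is linear. Therefore
$$F(z,0)=A_1\big((gz+z_1)^{-1}\big),\qquad z\in T,\tag{7}$$
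where $z_1:=b+i\mathbf 1$ and $A_1$ is affine and injective.

*Step 2: rescaling at infinity.* Put $o:=(i\mathbf 1,0)$ and
$$F_t:=(F\circ\delta_t)'(o)^{-1}\big(F\circ\delta_t-F(\delta_t(o))\big).$$
By Lemma 14, along some sequence $t\to\infty$ the mappings $F_t$ converge to a convex model $\Phi$ of $S$.

Let $\sigma_t(z):=-(gz+z_1/t)^{-1}$. By (7),
$$F_t(z,0)=L_t\big(\sigma_t(z)-\sigma_t(i\mathbf 1)\big)$$
with $L_t:U_{\mathbb C}\to\mathbb C^n$ linear. Since $F_t'(o)=\operatorname{id}$, the composition $L_t\circ\sigma_t'(i\mathbf 1)$ is the inclusion $U_{\mathbb C}\subset\mathbb C^n$. As $t\to\infty$, the mappings $\sigma_t$ converge to the automorphism $\sigma(z):=-(gz)^{-1}$ of $T$. Hence $L_t$ converges to an injective linear mapping $L$, and
$$\Phi(z,0)=L\big(\sigma(z)-\sigma(i\mathbf 1)\big),\qquad z\in T.\tag{8}$$

*Step 3: new automorphisms of $S$.* By (8), for each $a\in U\setminus\{0\}$ the set $\Phi(S)$ contains a real line with direction $La$. An open convex set containing a line is invariant under translations along that line. So
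$$x\mapsto\Phi^{-1}(\Phi(x)+sLa),\qquad s\in\mathbb R,$$
is a one-parameter group of automorphisms of $S$. It preserves $T$, where it acts by $z\mapsto\sigma^{-1}(\sigma(z)+sa)$.

Let $\mathfrak t\subset\mathfrak{aut}(S)$ be the subalgebra of fields tangent to $T$, and let $\rho:\mathfrak t\to\mathfrak{aut}(T)$ be the restriction. We have shown that $\rho(\mathfrak t)$ contains the fields $\sigma'(z)^{-1}a$, $a\in U$. They are homogeneous of degree $2$, because $\sigma$ is homogeneous of degree $-1$. By (B) they belong to $\mathfrak p$, and since $\dim\mathfrak p=\dim U$ they make up all of $\mathfrak p$.

Clearly also $U\subset\rho(\mathfrak t)$. The subalgebra generated by $U$ and $\mathfrak p$ is normalized by $\mathfrak h$, so by (B) it is an ideal of the simple algebra $\mathfrak{aut}(T)$. Therefore
$$\rho(\mathfrak t)=\mathfrak{aut}(T).\tag{9}$$

*Step 4: conclusion.* By (9), the automorphisms of $S$ preserving $T$ act transitively on $T$. The automorphisms (2) move any point of $S$ into $T$. Thus $S$ is homogeneous.

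Let $\mathfrak i$ be a non-zero ideal of $\mathfrak{aut}(S)$. By Lemma 12 and (9), $\rho(\mathfrak i\cap\mathfrak t)$ is a non-zero ideal of $\mathfrak{aut}(T)$, and hence is all of $\mathfrak{aut}(T)$. So no non-zero ideal of $\mathfrak{aut}(S)$ is solvable, and no two non-zero ideals commute. This means that $\mathfrak{aut}(S)$ is simple. By (C), $S$ is symmetric, and it is irreducible.

Finally, $T$ is the fixed point set of the automorphism $(z,u)\mapsto(z,-u)$. A fixed point set of an automorphism of a ball is an affine section of the ball, whereas $T$ has rank $\geq2$. So $S$ is not biholomorphic to a ball, and its rank is at least $2$. By (E), $D$ is as in (b). ∎

## 4. The case of a polyhedral tube

*Proof of Theorem 6.* Write $G_n=\mathbb R^n+iB$. The real translations show that Corollary 3 applies to $G_n$. Let $F$ be a convex model, and put
$$h_0(z):=z_1+\dots+z_n-i,\qquad h_j(z):=z_j,\quad j=1,\dots,n.$$
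Each $h_j$ maps $G_n$ into $\mathbb H$.

Fix $j\in\{0,\dots,n\}$. Since $n\geq2$, the set $B_j:=\{y\in\bar B:\operatorname{Im}h_j(iy)=0\}$ is a facet of $B$. Choose $e\in\mathbb R^n$ with positive coordinates and $h_j'(e)=1$. Consider a point
$$p=x+i(q+te),$$
where $x\in\mathbb R^n$, $t>0$, and $q$ lies in the relative interior of $B_j$.

Let $\xi\in\ker h_j'$. For small $\varepsilon>0$ we have $q+\varepsilon\operatorname{Im}(\lambda\xi)\in B_j$ for all $\lambda\in E$. Hence
$$\varphi_\lambda(\zeta):=p+(\zeta-i)te+\varepsilon\lambda\xi\in G_n,\qquad\lambda\in E,\ \zeta\in\mathbb H.$$
The function $h:=(h_j-\operatorname{Re}h_j(p))/t$ maps $G_n$ into $\mathbb H$ and satisfies $h(\varphi_\lambda(\zeta))=\zeta$. By Corollary 3,
$$h_j'(\Gamma_p(\xi,b))=0,\qquad\xi\in\ker h_j',\ b\in\mathbb C^n.$$
The points $p$ considered form a non-empty open set, so by the identity principle this holds for all $p\in G_n$.

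Thus each endomorphism $\Gamma_p(\cdot,b)$ preserves all coordinate hyperplanes and the hyperplane $\{z_1+\dots+z_n=0\}$. Such an endomorphism is scalar, so $\Gamma_p(\xi,b)=\alpha_p(b)\,\xi$ for some linear functional $\alpha_p$. The symmetry of $\Gamma_p$ gives $\alpha_p(b)\xi=\alpha_p(\xi)b$ for all $\xi$ and $b$. As $n\geq2$, this forces $\alpha_p=0$. Hence $F''=0$. ∎
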